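# Directed survivable network design with any fixed number of faults

Claude

*Autonomous unpublished manuscript*

**Abstract.** In directed survivable network design we seek a cheapest subgraph that contains a prescribed number of disjoint paths for each given pair of vertices. For every fixed bound on the requirements, we give a polynomial-time $O(n^{2/3+\varepsilon})$-approximation. This matches the best ratio known when all requirements are 1. To our knowledge, no sublinear ratio was known even for requirement 2. The result holds for arbitrary lists of failure scenarios of bounded size. The ratio improves to $O(n^\varepsilon)$ for a single source and to $O(\log n)$ for a single pair.

## 1. Introduction

Let $G=(V,E)$ be a simple digraph with $n$ vertices and edge costs $c\ge0$. A *demand* is a triple $(s,t,F)$, where $F$ is a set of at most $k$ edges and vertices other than $s,t$. An edge set $H$ *serves* the demand if $H-F$ contains an $s$–$t$ path. We want a cheapest edge set serving a given list of demands, all of which $E$ serves. This is the directed form of the bulk-robust model of Adjiashvili, Stiller and Zenklusen [ASZ].

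By Menger's theorem, the problem includes *directed survivable network design* with requirements at most $k+1$, for either edge-disjoint or internally vertex-disjoint paths.

### Previous results

* **Arbitrary pairs.** The case $k=0$ is Directed Steiner Forest. Feldman, Kortsarz and Nutov [FKN] gave the first sublinear ratio, $O(n^{4/5+\varepsilon})$. The best ratio for general costs is $O(n^{2/3+\varepsilon})$, due to Berman et al. [BBMRY]. We know of no $o(n)$ ratio for any $k\ge1$.
* **One source.** Ratio $O(n^\varepsilon)$ is known for connectivity 1 (Zelikovsky [Ze], Charikar et al. [C+]) and for connectivity 2 (Grandoni and Laekhanukit [GL]). For connectivity at least 3, nontrivial ratios were known only for restricted instances, such as shallow [L] or quasi-bipartite [CLWZ] ones. Unless NP = ZPP, the ratio must grow exponentially with the connectivity [LCLZ].
* **Arbitrary scenarios.** For bounded scenario size, Chekuri and Jain [CJ] obtained polylogarithmic ratios in undirected graphs.

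### New results

**Theorem 1.** Fix $k$ and $\varepsilon>0$. There are randomized polynomial-time algorithms that, with high probability, achieve ratio

* **(a)** $O(n^{2/3+\varepsilon})$ for arbitrary demands;
* **(b)** $O(n^\varepsilon)$ if all demands have the same source;
* **(c)** $O(\log n)$ if all demands have the same source and the same sink.

Part (a) is the main result. Part (b) includes rooted $\ell$-connectivity on general digraphs for every fixed $\ell$. The hidden constants and the exponents of the running times depend on $k$ and $\varepsilon$.

### Approach

We build on the tree embedding that Laekhanukit [L] introduced for shallow single-source instances. It unfolds the graph into a tree of short sequences. A bound on in-degrees limits the number of copies of each edge of a solution. One then takes the union of many independent roundings of an LP on the tree.

A general solution is not shallow, and different demands may need different routes to the same vertex. We therefore embed only *clean* path systems, in which no path passes through any of the system's failure sets. Section 6 uses the embedding to find a cheap random subgraph that can stand in for any one clean system with well-spread endpoints. Section 7 shows that a small number of such rounds simulates an arbitrary single-source solution. Section 8 handles arbitrary pairs.

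## 2. Tools

Assume $k\ge1$ and $\varepsilon<1$, and put $g=2^k$. The notation $\tilde O$ hides polylogarithmic factors. Paths are simple and may be trivial. The *interior* of a path excludes its two ends.

**Fact A** (Baswana, Choudhary and Roditty [BCR]). Given a digraph and a root $r$, one can find in polynomial time a subgraph with all in-degrees at most $g$ and the following property. After deleting any $k$ or fewer edges and vertices other than $r$, the same vertices are reachable from $r$ in the subgraph as in the digraph. (Mixed failures reduce to edge failures by splitting vertices.)

**Fact B** (Kim, Kratsch, Pilipczuk and Wahlström [KKPW, Theorem 3.1]). Given a digraph $X$ and vertices $s,t$, one can sample in polynomial time a set $A$ of infinite-capacity arcs with the following property. Let $F$ be any inclusion-minimal $s$–$t$ edge cut of size at most $k$. With probability $2^{-O(k^4\log k)}$, the set $F$ is a minimum cut of $X+A$, and the same vertices are reachable from $s$ in $X-F$ and in $X+A-F$.

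**Fact C** (Motzkin and Straus [MS]). Suppose a graph has independence number at most $g$ and vertex weights $w_i\ge0$. Then the sum of $w_iw_{i'}$ over ordered pairs of equal or adjacent vertices is at least $(\sum_iw_i)^2/g$.

## 3. A single pair

**Lemma 2.** Let $\mathcal F$ be a family of failure sets of size at most $k$. Suppose capacities $x\ge0$ support a unit $s$–$t$ flow in $G-F$ for every $F\in\mathcal F$. In randomized polynomial time we can find an edge set of cost $O(\log(2+|\mathcal F|))\,c(x)$ that serves every $(s,t,F)$.

*Proof.* Split vertices so that only edges fail, and close $\mathcal F$ under subsets. Buy a shortest $s$–$t$ path, at cost at most $c(x)$.

Proceed in stages $j=1,\dots,k$. At the start of stage $j$, the bought set $X$ serves all members of $\mathcal F$ of size less than $j$. So each unserved $F$ of size $j$ is a minimal cut of $X$. Let $R_F$ be the set of vertices reachable from $s$ in $X-F$, and let $B_F$ be the set of vertices that reach $t$ in $X-F$. These sets are disjoint.

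A *trial* applies Fact B to $X$ and to its reverse, and computes maximum flows in the two augmented graphs. If both have value $j$, this gives two systems of $s$–$t$ paths, $P_1,\dots,P_j$ and $P'_1,\dots,P'_j$. Each system uses every edge of $X$ at most once. Number the second system randomly.

The trial *captures* $F$ if we can write $F=\{f_1,\dots,f_j\}$ so that, for each $a$:

* $f_a$ lies on both $P_a$ and $P'_a$;
* the part of $P_a$ before $f_a$ lies in $R_F$;
* the part of $P'_a$ after $f_a$ lies in $B_F$.

By Fact B this has probability $\Omega(1)$. Hence $O(\log(2+|\mathcal F|))$ trials capture every unserved set of size $j$; we restart if they do not. It suffices to serve the sets captured by one trial at cost $O(c(x))$.

Let $E_a$ be the set of $a$-th edges of the captured sets. Fix a captured $F$. Call $e\in E_a\setminus\{f_a\}$ *early* if it precedes $f_a$ on $P_a$, and *late* otherwise. The ends of an early edge lie in $R_F$.

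The ends of a late edge $e$ lie in $B_F$. To see this, let $e$ belong to the captured set $F'$. Both ends of $f_a$ lie in $R_{F'}$, so $f_a$ cannot follow $e$ on $P'_a$. Thus $e$ follows $f_a$ on $P'_a$.

Let $S_a(F)\subseteq R_F$ be the heads of the early edges of $E_a$. Let $T_a(F)\subseteq B_F$ be the tails of the late ones. Put $S_0(F)=\{s\}$, $T_0(F)=\{t\}$ and $G'=G-\bigcup_aE_a$.

Every $s$–$t$ path in $G-F$ has a subpath in $G'$ from some $S_a(F)$ to some $T_b(F)$. So for some $(a,b)$, the capacities $x$ support a flow of value $(k+1)^{-2}$ between these two sets in $G'$. Group the sets $F$ by $(a,b)$. Buying any path in $G'$ from $S_a(F)$ to $T_b(F)$ serves $F$.

Within a group the source sets form a chain, and so do the sink sets. Keep only the (source set, sink set) pairs that are minimal under componentwise inclusion. They can be numbered so that $S^1\subset\dots\subset S^h$ and $T^1\supset\dots\supset T^h$.

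Add new vertices $o_1,\dots,o_{h+1}$ to $G'$, with free infinite-capacity arcs from $o_l$ to $S^l$ and from $T^l$ to $o_{l+1}$. Every $o_1$–$o_{h+1}$ cut separates some $o_l$ from $o_{l+1}$, so it has capacity at least $(k+1)^{-2}$. A shortest $o_1$–$o_{h+1}$ path therefore costs at most $(k+1)^2c(x)$. Buy it.

For each $l$, this path visits two consecutive new vertices $o_{l'},o_{l''}$ with $l'\le l<l''$. Between them it runs in $G'$ from $S^{l'}\subseteq S^l$ to $T^{l''-1}\subseteq T^l$. So the whole group is served. ∎

Applying Lemma 2 to an optimal solution of the flow LP proves Theorem 1(c).

## 4. A single source: exchange and mixing

In Sections 4–7 all demands have source $r$. We subdivide edges so that only vertices fail. The demands are $(r,t_i,F_i)$ for $i\in[N]$. Let $\nu$ be an upper bound on $|V|$, $|E|$ and $N$; we may assume that $\nu$ is large. For an edge set $X$, write
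$$R_i(X)=\{v: v\text{ is reachable from }r\text{ in }X-F_i\}.$$

Our goal is the following statement. The algorithm in it does not know $I$.

**Theorem 3.** Given $\tau\ge0$ and $Q\ge1$, we can compute in polynomial time a random edge set $X$ of expected cost $O(\nu^{6\varepsilon})\,\tau\,(1+N/Q)$ with the following property. Let $I$ be any fixed set of at most $Q$ demands that can be served at cost at most $\tau$. Then the expected number of demands of $I$ not served by $X$ is at most $Q/8$.

A *request* is a pair $(i,P)$, where $P$ is a path from $r$ that avoids $F_i$. Consider requests ending at a common vertex $y$. We say that $(i,P)$ is *covered* by $(i_1,P_1),\dots,(i_m,P_m)$ if, for every edge set $Z\supseteq P_1\cup\dots\cup P_m$,
$$V(P)\cap(F_{i_1}\cup\dots\cup F_{i_m})\subseteq R_i(Z)\quad\Longrightarrow\quad y\in R_i(Z).$$

Part (ii) of the next lemma is a form of the anti-isolation lemma of [PW].

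**Lemma 4.**

1. For every edge set $X$ and vertex set $U$, there is $U'\subseteq U$ with $|U'|\le g$ such that every $R_i(X)$ that meets $U$ also meets $U'$.
2. Let $i_0,\dots,i_g$ be demands, and let $\mathcal B$ be a family of paths whose interiors avoid every $F_{i_a}$. Suppose that for each $a$ some concatenation of members of $\mathcal B$ leads from $r$ to a vertex $p_a$ and avoids $F_{i_a}$. Then for some $a\ne a'$, such a concatenation leads from $r$ to $p_{a'}$ and avoids $F_{i_a}$.
3. In any list of requests ending at $y$, at most $g$ are not covered by the rest of the list.

We refer to these parts as (i), (ii) and (iii).

*Proof.* (i) Add a new sink with arcs from $U$, and apply Fact A. Let $U'$ be the remaining in-neighbours of the sink.

(ii) Form a digraph with one arc for each member of $\mathcal B$. Apply (i) in this digraph to $\{p_0,\dots,p_g\}$. Choose at most $g$ indices representing $U'$, and let $a$ be another index.

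(iii) The case $y=r$ is trivial. Otherwise suppose that $g+1$ requests $(i_a,P_a)$ are not covered. Cut their paths into pieces at the vertices of $\Phi=\bigcup_aF_{i_a}$. Let $\mathcal B$ consist of the non-last pieces, and let $p_a$ be the start of the last piece of $P_a$.

Take the walk given by (ii) and append the last piece of $P_{a'}$. The result is an $r$–$y$ walk avoiding $F_{i_a}$. Every piece of $P_a$ that it uses ends in $V(P_a)\cap\Phi$. After the last such piece, or from $r$ if there is none, it uses only the other paths. So $(i_a,P_a)$ is covered, a contradiction. ∎

Let $Z_1,\dots,Z_m$ be edge sets. A pair $(i,y)$ is *private with colour $s$* if $y\in R_i(Z_s)$ and $y\notin R_i(\bigcup_{s'\ne s}Z_{s'})$. A pair has at most one colour.

**Lemma 5 (mixing).** Give the private pairs nonnegative weights. Suppose each colour has weight at most $A_i$ at each demand $i$, and at most $B_y$ at each vertex $y$. Put $\Lambda=\sum_iA_i+\sum_yB_y$. Then the total weight is at most $3\nu^\varepsilon\Lambda$, whatever the value of $m$.

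*Proof.* Put $K=\nu^\varepsilon$. A *$(W,\Gamma)$-system* consists of labels $j$ with associated vertices $y_j$, probability vectors $\alpha$ on demands and $\beta$ on labels, and weights $w(i,j)\ge0$ of total $W$. A weight $w(i,j)$ may be positive only if $(i,y_j)$ is private, and it carries that pair's colour. We require:

* (S1) $\sum_jw(i,j)\le\alpha_i$ and $\sum_iw(i,j)\le\beta_j$;
* (S2) restricted to any one colour, these sums are at most $\alpha_i/K$ and $\beta_j/K$;
* (S3) $w(i,j)\le\Gamma\alpha_i\beta_j$.

Summing (S3) gives $W\le\Gamma$.

*An initial system.* Suppose the lemma fails, and scale the total weight down to $3K\Lambda$. Repeatedly delete any demand of weight below $KA_i$ and any vertex of weight below $KB_y+K\Lambda/\nu$. This removes weight at most $2K\Lambda$. Normalize what remains, and let $\alpha,\beta$ be its marginals. Every remaining vertex has $\beta_y\ge1/(3\nu)$, so we have a $(1,3\nu)$-system.

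*Claim.* If $K\ge2g/W$, then a $(W,\Gamma)$-system yields a $(W',\Gamma/K)$-system with $W'\ge W^2/(4gk)$.

Fix $j$ and consider the demands $i$ with $w(i,j)>0$. Write $i\to_ji'$ if, for some $v\in F_{i'}$, the pair $(i,v)$ is private with the same colour as $(i,y_j)$.

Among any $g+1$ of these demands with distinct colours there is an arrow. Indeed, route each of them to $y_j$ inside the edge set of its colour. By Lemma 4(iii), one of these requests is covered by the others; say it is $(i,P)$, of colour $s$. Put $Z=\bigcup_{s'\ne s}Z_{s'}$. Since $y_j\notin R_i(Z)$, some $v\in V(P)\cap F_{i'}$ lies outside $R_i(Z)$. Also $v\in R_i(Z_s)$, so $i\to_ji'$.

Let $m_j=\sum_iw(i,j)$. Ordered pairs of the same colour have total product weight at most $m_j\beta_j/K$. Join two demands if they have the same colour or there is an arrow between them. Fact C gives
$$\sum_{i\to_ji'}w(i,j)w(i',j)\ge\tfrac12\bigl(m_j^2/g-m_j\beta_j/K\bigr).$$
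Divide by $\beta_j$ and sum over the labels with $\beta_j>0$. By Cauchy–Schwarz the result is at least $\frac12(W^2/g-W/K)\ge W^2/(4g)$.

List $F_{i'}$ as $f_{i',1},\dots,f_{i',k}$, padding with $r$. For $l\in[k]$, define
$$w_l(i,i')=\sum_j\frac{w(i,j)\,w(i',j)}{\beta_j},$$
where the sum is over those $j$ for which $(i,f_{i',l})$ is private with the same colour as $(i,y_j)$. Some $w_l$ has total at least $W^2/(4gk)$. Use these weights, with the demands as the new labels, $y_{i'}=f_{i',l}$, and both probability vectors equal to $\alpha$.

Summing over $i'$ first gives (S1) and (S2) at the demand $i$. Summing over $i$ first gives them at the label $i'$. For fixed $(i,i')$, all contributing pairs $(i,y_j)$ have the same colour. Hence $w_l(i,i')\le(\alpha_i/K)\,\Gamma\alpha_{i'}$. This proves the claim.

Apply the claim $\lceil2/\varepsilon\rceil$ times. Then $W$ is still at least a positive constant, while $\Gamma\le3/\nu$. This contradicts $W\le\Gamma$. ∎

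## 5. Rounding many small flows

Fix
$$h^*=\lceil2/\varepsilon\rceil+1,\qquad \zeta=\varepsilon/2^{h^*+3},\qquad \eta=\nu^{-\zeta}.$$
The next lemma will realize one level of the tree embedding. Its flows may have tiny values, so scaling them up and applying Lemma 2 would be too expensive.

**Lemma 6.** We are given an edge set $X$ and polynomially many *links* $\sigma$. Each link has a vertex $y_\sigma$, a budget $b_\sigma$, and capacities $x^\sigma$ with $c(x^\sigma)\le b_\sigma$. For each demand $i$, it also has a flow of value $z_{\sigma,i}\ge0$ from $R_i(X)$ to $y_\sigma$ in $G-F_i$. This flow respects $x^\sigma$ and costs at most $b_\sigma z_{\sigma,i}$.

Put $W=N+\sum_{\sigma,i}z_{\sigma,i}$. In polynomial time we can find a random $Z$ of cost $O(\nu^{2\varepsilon})\sum_\sigma b_\sigma$ such that
$$\mathbb E\sum_{(\sigma,i):\ y_\sigma\notin R_i(X\cup Z)}z_{\sigma,i}=O(\eta W).$$

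*Proof.* Give the edges of $X$ cost zero and unlimited capacity. Decompose the flows into weighted paths. Extend each path back to $r$ within $X-F_i$, and remove cycles. Each link now has a collection of weighted requests. Discard those costing more than $b_\sigma/\eta$; their total weight is at most $\eta W$.

Put $\delta=\nu^{-\varepsilon}$ and $\gamma_0=1$. Define $m_h=\lceil\gamma_h/\eta\rceil$ and $\gamma_{h+1}=km_h\gamma_h$. By induction $\gamma_h=O(\eta^{1-2^h})$. So both $\gamma_h$ and $m_h/\eta$ are $O(\nu^{\varepsilon/8})$ for $h<h^*$.

Each link will have a set $C_h(\sigma)$ of at most $\gamma_h$ *checkpoints*, starting from $C_0(\sigma)=\{y_\sigma\}$. Let $n_h=|\bigcup_\sigma C_h(\sigma)|$.

In step $h$ we process each checkpoint $v$. Collect the requests that pass through $v$ and belong to links with $v\in C_h(\sigma)$. Truncate them at $v$. Call a demand *heavy at $v$* if its requests in this collection have weight at least $\delta$. Let $\mathcal L_v$ consist of the requests of the other demands.

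1. Connect $r$ to $v$ for all demands heavy at $v$. Use Lemma 2 with capacities $\delta^{-1}\sum_{\sigma:v\in C_h(\sigma)}x^\sigma$.
2. If $\mathcal L_v$ has weight less than $\eta W/n_h$, *abandon* it.
3. Otherwise draw $m_h$ independent requests from $\mathcal L_v$ in proportion to weight, and buy their paths.

Let $C_{h+1}(\sigma)$ be the union of the failure sets of the requests drawn at the vertices of $C_h(\sigma)$. Step $h$ costs
$$O\bigl(\gamma_h(\delta^{-1}\log\nu+m_h/\eta)\bigr)\sum_\sigma b_\sigma=O(\nu^{2\varepsilon})\sum_\sigma b_\sigma .$$

*The number of checkpoints falls.* We correlate the draws at different vertices, as in [KT]. Generate one sequence of independent uniform pairs $(i,\xi)\in[N]\times[0,\delta]$. The vertex $v$ accepts $(i,\xi)$ if $\xi$ is less than the weight of $i$ in $\mathcal L_v$. It then draws one of the requests of $i$ in proportion to weight. Its first $m_h$ acceptances give independent draws with the required distribution.

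If $\mathcal L_v$ is not abandoned, its acceptance probability is at least $\eta/(n_h\delta)$, because $W\ge N$. In particular $n_h\delta/\eta\ge1$. With probability at least $1-1/\nu$, all such vertices finish within the first $m_h\lceil3(\ln\nu)n_h\delta/\eta\rceil$ terms. If they do not, stop; this adds $O(W/\nu)$ to the expected loss.

Each term contributes at most $k$ new checkpoints, so $n_{h+1}\le\nu^{-\varepsilon/2}n_h$. Hence $n_{h^*}=0$.

*The loss is small.* Let $Z$ be the final bought set. Call a request $(i,P)$ of link $\sigma$ *$h$-bad* if some $v\in V(P)\cap C_h(\sigma)$ lies outside $R_i(X\cup Z)$. In that case $i$ is not heavy at $v$, and one of the following holds:

* $\mathcal L_v$ was abandoned;
* the truncated request is not covered by the draws at $v$;
* the request is $(h+1)$-bad.

The first case accounts for weight at most $\eta W$. By Lemma 4(iii) and symmetry, a fresh draw from $\mathcal L_v$ is uncovered with probability at most $g/(m_h+1)$. The collections $\mathcal L_v$ have total weight at most $\gamma_hW$. So the second case accounts for expected weight at most $g\eta W$.

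No request is $h^*$-bad. Therefore the $0$-bad requests have expected weight $O(\eta W)$. ∎

## 6. The tree embedding

Fix $\tau$ and $Q$. Let $X$ be the set of edges bought so far. Let $u:V\to\mathbb Z_{\ge0}$ have polynomially bounded total $|u|=\sum_yu(y)$.

A *routing* is a set $I$ of at most $Q$ demands together with paths $P_i$, $i\in I$, whose union costs at most $\tau$. Each $P_i$ starts in $R_i(X)$, avoids $F_i$, and ends at some vertex $y_i$. The routing is

* *clean* if no $F_j$ with $j\in I$ meets the interior of any $P_i$;
* *$\kappa$-balanced* if, for every $y$, at most $\kappa u(y)$ demands have $y_i=y$.

The *loss* of an edge set $Z$ on the routing is $|\{i\in I:y_i\notin R_i(X\cup Z)\}|$.

**Proposition 7.** Put $T=\lceil(N+|u|)/Q\rceil$. In polynomial time we can sample a set $Z$ of expected cost $O(\nu^{5\varepsilon})T\tau$ that has expected loss $O(\eta Q)$ on every fixed clean $1$-balanced routing.

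### 6.1 The LP

Let $D=\lceil1/\varepsilon\rceil$ and $\Delta=\lceil\nu^\varepsilon\rceil$. A *budget* is $0$ or a number $2^ac_e$ with $e\in E$ and $0\le a\le\lceil\log_2\nu\rceil$. Every edge set has a budget between its cost and twice its cost.

The tree has a root $\varnothing$. Its nodes at level $j\in\{0,\dots,D\}$ are all sequences
$$\sigma=(v_0,(v_1,b_1),\dots,(v_j,b_j))$$
of vertices and budgets, with ancestors given by prefixes. Such a node *ends at* $v_j$. Put $b_\sigma=b_j$ if $j\ge1$, and $b_\sigma=0$ otherwise. As in [GL], each step of the tree is represented by flows in $G$.

The nonnegative variables are numbers $p_\sigma,z_{\sigma,i}$ and edge vectors $x^\sigma,f^{\sigma,i}$. The constraints are as follows.

* (L1) $p_\varnothing=1$, $\ p_\sigma\le p_{\mathrm{parent}(\sigma)}$, and $\sum_\sigma b_\sigma p_\sigma\le2Dg^{D+1}\Delta\tau$.
* (L2) $z_{\sigma,i}\le p_\sigma$ and $\sum_iz_{\varnothing,i}\le Q$. At a non-leaf, $z_{\sigma,i}$ is the sum of its values at the children. Also $z_{\sigma,i}=0$ if $v_0\notin R_i(X)$ or some $v_l\in F_i$.
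* (L3) For all $\sigma$ and $y$, the sum of $z_{\lambda,i}$ over all $i$ and all leaves $\lambda$ in the subtree of $\sigma$ that end at $y$ is at most $u(y)p_\sigma$.
* (L4) At level $j\ge1$, $f^{\sigma,i}$ is a flow of value $z_{\sigma,i}$ from $v_{j-1}$ to $v_j$ in $G-F_i$, and
$$f^{\sigma,i}\le x^\sigma,\qquad c(f^{\sigma,i})\le b_\sigma z_{\sigma,i},\qquad c(x^\sigma)\le b_\sigma p_\sigma.$$

If $v_{j-1}=v_j$, the flow in (L4) may use the trivial path.

Let $\phi(i,y)$ be the sum of $z_{\lambda,i}$ over the leaves $\lambda$ ending at $y$. Let $\mathcal K\subseteq[0,1]^{[N]\times V}$ be the polytope of all vectors $\phi$ obtained in this way. The LP has polynomial size.

**Lemma 8.** For every clean $1$-balanced routing, the indicator vector of $\{(i,y_i):i\in I\}$ lies in $\mathcal K$.

*Proof.* Let $H=\bigcup_iP_i$. Call a path in $H$ *safe* if its interior avoids $\bigcup_{i\in I}F_i$.

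For each vertex $v$, apply Lemma 4(i) to the starting vertices of the safe paths that end at $v$. This gives a family $\mathcal P_v$ of at most $g$ safe paths ending at $v$. If any safe path leads from $R_i(X)$ to $v$, then a member of $\mathcal P_v$ does.

For $j=2,\dots,D$, sample $\Delta^{j-1}$ *level-$j$ edges* of $H$, independently and in proportion to cost. Sample none at level 1, and none at all if $c(H)=0$. Let $V_{j-1}$ be the set of heads of the level-$j$ edges, and let $V_D=V$. Then $|V_j|\le\Delta^j$.

For $v\in V_j$ and $P\in\mathcal P_v$, the *level-$j$ stub* of $P$ is the part of $P$ after its last level-$j$ edge. If $P$ has no such edge, the stub is all of $P$.

Suppose level $j$ has $m$ samples. One further sample lands in the stub only if it lies on $P$ strictly after all the other samples on $P$. By symmetry this has probability at most $1/(m+1)$. So the stub has expected cost at most $\tau/\Delta^{j-1}$. Fix samples for which all stubs together cost at most $Dg\Delta\tau$. Let $b_j(v)$ be a budget for the union of the level-$j$ stubs into $v$.

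We build a leaf for each $i\in I$, working backwards from $v_D=y_i$. We maintain that $v_j\in V_j\setminus F_i$ and that some safe path leads from $R_i(X)$ to $v_j$. Choose such a path $P$ in $\mathcal P_{v_j}$; it avoids $F_i$. Step $j$ of the leaf uses the level-$j$ stub of $P$, with budget $b_j(v_j)$. Let $v_{j-1}$ be the start of that stub.

If $P$ contains a level-$j$ edge, the invariant holds for $v_{j-1}$. Otherwise $v_{j-1}\in R_i(X)$, and we fill the remaining steps with trivial paths of budget 0.

Set $p_\sigma=1$ on all prefixes of these leaves, and $z_{\sigma,i}=1$ on the prefixes of the leaf of $i$. Let $f^{\sigma,i}$ be the path used by $i$ in that step. Let $x^\sigma$ be the indicator of the union of these paths. All other variables are zero. Then (L2) and (L4) hold, and (L3) follows from balance.

A node whose last step is a level-$j$ stub into $v$ is determined by at most $j$ choices, each among at most $g$ paths. So each budget $b_j(v)$ is counted at most $g^D$ times; this is the counting argument of [L]. The budgets $b_j(v)$ sum to at most $2Dg\Delta\tau$, which gives (L1). ∎

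### 6.2 Rounding

Let $U(Z)=\{(i,y):y\notin R_i(X\cup Z)\}$.

**Lemma 9.** Given $\phi\in\mathcal K$, we can sample $Z$ of expected cost $O(\nu^{5\varepsilon})T\tau$ with $\mathbb E\,\phi(U(Z))=O(\eta Q)$.

*Proof.* A *batch* runs the rounding of [GKR] on $T$ independent copies of the tree. The root is kept. Each child $\sigma$ of a kept node is kept independently with probability $p_\sigma/p_{\mathrm{parent}(\sigma)}$.

At a kept node, give $(\sigma,i)$ the weight $z_{\sigma,i}/p_\sigma$. This equals the expected total weight of $i$ at the kept children of $\sigma$. So every level has expected weight at most $TQ$.

Reveal the levels in order. At level $j\ge1$, apply Lemma 6 with the kept nodes of all $T$ copies as links, dividing capacities and flows by $p_\sigma$. The role of $X$ is played by $X$ together with the batch's earlier purchases. Include only the flows of those demands for which $v_{j-1}$ is already reachable.

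Call $(\sigma,i)$ *failed* if, after its level is processed, the end of $\sigma$ is not reachable for $i$. No weight fails at level 0. By Lemma 6, the expected failed weight grows by $O(\eta(N+TQ))=O(\eta TQ)$ per level. By (L1), the batch has expected cost $O(\nu^{3\varepsilon})T\tau$.

Let $w^0(i,y)$ be the total weight of $i$ at kept leaves ending at $y$. Then $\mathbb Ew^0=T\phi$. Define the loads $L_i=\sum_yw^0(i,y)$ and $L'_y=\sum_iw^0(i,y)$.

Two leaves $\lambda,\lambda'$ of one copy, with lowest common ancestor $\sigma$, are both kept with probability $p_\lambda p_{\lambda'}/p_\sigma$. A leaf has $D+2$ ancestors, counting itself. Therefore (L2) and (L3) give
$$\mathbb EL_i^2\le\mathbb EL_i\,(\mathbb EL_i+D+2),\qquad \mathbb E(L'_y)^2\le\mathbb EL'_y\,\bigl(\mathbb EL'_y+(D+2)u(y)\bigr).$$
Put
$$A_i=(\mathbb EL_i+D+2)/\eta,\qquad B_y=\bigl(\mathbb EL'_y+(D+2)u(y)\bigr)/\eta.$$
Then $\mathbb E[L_i\mathbf 1_{L_i>A_i}]\le\eta\,\mathbb EL_i$, and the same holds for $L'_y$ and $B_y$. Also $\Lambda=\sum A_i+\sum B_y=O(TQ/\eta)$.

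Obtain $w$ from $w^0$ by removing the failed weight, all weight at demands with $L_i>A_i$, and all weight at vertices with $L'_y>B_y$. The expected weight removed is $O(\eta TQ)$.

Let $Z$ be the union of $m=\lceil\nu^\varepsilon/\eta^2\rceil$ independent batches. Its expected cost is $O(\nu^{5\varepsilon})T\tau$.

For the analysis, draw one more batch. Let $Z_s$ consist of $X$ and the purchases of batch $s$. Give each private pair of colour $s$ the weight $w_s$ from that batch. By Lemma 5 the private pairs weigh at most $3\nu^\varepsilon\Lambda$ in total.

Every pair of $U(Z)$ with positive weight $w_{m+1}$ is private with colour $m+1$. By symmetry,
$$\mathbb E\,w_{m+1}(U(Z))\le3\nu^\varepsilon\Lambda/(m+1)=O(\eta TQ).$$
The last batch is independent of $Z$, so $T\,\mathbb E\,\phi(U(Z))=\mathbb E\,w^0_{m+1}(U(Z))=O(\eta TQ)$. ∎

*Proof of Proposition 7.* We use a minimax argument, like the one for stable lotteries in [CJMW], implemented by online linear optimization [Zi]. For $t=1,\dots,\nu^6$, solve the convex quadratic program
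$$\phi_t=\arg\max_{\phi\in\mathcal K}\Bigl(\sum_{t'<t}\phi(U(Z_{t'}))-\nu^3\|\phi\|_2^2\Bigr),$$
and obtain $Z_t$ from $\phi_t$ by Lemma 9.

Points of $\mathcal K$ and the indicator vectors of the sets $U(Z_t)$ have squared norm at most $\nu^2$. So the standard regret bound for follow-the-regularized-leader gives, for every $\phi\in\mathcal K$,
$$\sum_t\phi(U(Z_t))\le\sum_t\phi_t(U(Z_t))+O(\nu^5).$$
Output $Z=Z_t$ for a uniformly random $t$. Then $\mathbb E\,\phi(U(Z))=O(\eta Q+1/\nu)=O(\eta Q)$ for every fixed $\phi\in\mathcal K$. Now apply Lemma 8. ∎

Call a routing *$\kappa$-sparse* if each $F_j$, $j\in I$, meets the interiors of at most $\kappa$ distinct paths. A path used by several demands counts once.

**Corollary 10.** For an integer $\kappa\ge1$, the set $Z$ of Proposition 7 has expected loss $O(\kappa^2\eta Q\log\nu)$ on every fixed $\kappa$-sparse, $\kappa$-balanced routing.

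*Proof.* Mark each distinct path independently with probability $1/(\kappa+1)$. Select $i$ if $P_i$ is marked and no path whose interior meets $F_i$ is marked. The selected demands form a clean routing. Each demand is selected with probability at least $1/(e(\kappa+1))$.

So $O(\kappa\log\nu)$ clean routings cover $I$. Each splits into $\kappa$ routings that are $1$-balanced. Sum the losses. ∎

## 7. Proof of Theorem 3

Let $M=\lceil\nu^{\zeta/20}\rceil$ and $d^*=\lceil20/\zeta\rceil$, so that $M^{d^*}\ge\nu$.

**Algorithm.** Start with $X=\emptyset$ and $u(y)=|\{i:t_i=y\}|$. Run $M^7$ rounds, each with two steps.

1. For each $d=3,\dots,d^*$, draw a fresh *$d$-sample* that contains each demand independently with probability $M^{2-d}$. For each sampled $j$ and each $v\in F_j$, increase $u(v)$ by $M^{d-2}$.
2. Add to $X$ a set drawn by Proposition 7.

Throughout, $\mathbb E|u|=O(M^7N)$. So the expected cost is $O(M^{14}\nu^{5\varepsilon})\tau(1+N/Q)$, which is within the claimed bound.

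A *conflict* of a routing is an ordered pair $(i,j)\in I^2$ such that the interior of $P_i$ meets $F_j$.

**Lemma 11.** For every $d\in\{2,\dots,d^*\}$ and all constants $a,\gamma>0$, there is a constant $C$ such that the following holds for large $\nu$. Condition on the history before some round. Fix an $aM^2$-balanced routing with at most $M^dQ$ conflicts. After $CM^6$ further rounds, the expected number of $i\in I$ with $y_i\notin R_i(X)$ is at most $\gamma Q$.

Theorem 3 follows from this lemma. The $r$–$t_i$ paths of a solution for $I$ form a $1$-balanced routing with at most $|I|^2\le M^{d^*}Q$ conflicts. Take $d=d^*$ and $\gamma=1/8$, and note that $CM^6\le M^7$.

*Proof of Lemma 11.* Put $L=\lceil8/\gamma\rceil M^d$. Remove from $I$ every demand that takes part in more than $L$ conflicts. This removes at most $\gamma Q/4$ demands.

We use induction on $d$. If $d=2$, the remaining routing is $O(M^2)$-sparse and $O(M^2)$-balanced. By Corollary 10, one round has expected loss $o(Q)$.

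Now let $d\ge3$. Put $\rho=M^{2-d}$ and $\mu=2k\rho L+1=O(M^2)$. Let $X_0$ be the current bought set. Let $S$ be the intersection of $I$ with the next $d$-sample.

Call the vertices of $\bigcup_{j\in S}F_j$ *hubs*. From now on each hub $y$ has $u(y)\ge1/\rho$. Each hub is interior to $P_i$ for at most $L$ demands $i$. Cut every $P_i$ into *pieces* at its interior hubs.

With probability $1-o(1)$ the following statements hold. If they fail we give up, at expected loss $o(Q)$.

* (P1) Every $P_i$ has at most $\mu$ pieces.
* (P2) Every $F_j$, $j\in I$, meets the interior of $P_i$ for at most $\mu$ demands $i\in S$.
* (P3) The interior of every piece meets $F_j$ for at most $M^{d-1}$ demands $j\in I$.

The first two follow from Chernoff bounds. For (P3), a subpath whose interior meets more than $M^{d-1}$ failure sets has no interior hub with probability at most $e^{-M}$. There are at most $\nu^3$ subpaths.

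**Most pieces can be bypassed.** Let $i\in I\setminus S$. A non-last piece of $P_i$, ending at $y$, is *helped* if there is a walk to $y$ that

* avoids $F_i$;
* starts at $r$ or at the end of an earlier piece of $P_i$;
* consists of edges of $X_0$ and of non-last pieces of paths $P_j$ such that $j\in S$ and $y$ is interior to $P_j$.

All other pieces, including the last one, are *hard*. Let $h(i,S)$ be the number of hard non-last pieces of $P_i$. These definitions make sense for any subset of $I$ in place of $S$. We claim that every $S'\subseteq I$ satisfies
$$\sum_{i\in S'}h(i,S'\setminus\{i\})\le gk|S'|.\tag{1}$$

Since $P_i$ avoids $F_i$, it has the same pieces for $S'$ as for $S'\setminus\{i\}$. The set $S'$ has at most $k|S'|$ hubs. So it suffices to show that at most $g$ of the pieces counted in (1) end at any one hub $y$.

Suppose $g+1$ of them do. They belong to distinct demands. Apply Lemma 4(ii) to these demands and to the starts of these pieces. Let $\mathcal B$ consist of the edges of $X_0$ and the earlier pieces of these $g+1$ paths. We obtain two of the demands, $i\ne i'$, and a walk avoiding $F_i$ from $r$ to the start of the piece of $i'$.

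Append that piece. The walk now ends at $y$ and still avoids $F_i$. Delete everything up to and including the last piece taken from $P_i$, if there is one. Each remaining piece avoids $F_i$, so it is also a piece for $S'\setminus\{i\}$. Thus the piece of $i$ is helped, a contradiction. This proves (1).

We now average (1), as in the sampling lemma of [GW]. The event $i\in S$ is independent of $S\setminus\{i\}$, so
$$\mathbb E\sum_{i\in I\setminus S}h(i,S)=\frac{1-\rho}{\rho}\,\mathbb E\sum_{i\in S}h(i,S\setminus\{i\})\le gkQ.$$
Give up on the demands with more than $C_1=\lceil4(gk+1)/\gamma\rceil$ hard pieces, and on the demands in $S$. The expected loss is at most $\gamma Q/4+Q/M$.

**A schedule.** Give each remaining demand $i$ a list of *tasks* by going through its pieces in order.

* A hard piece is a *hard task*.
* A helped piece is replaced by the pieces on its helping walk, which we call *borrowed tasks*. We shorten the walk first so that no piece repeats.

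By (P1) and (P2), the list has at most $\mu^3$ borrowed tasks. It has at most $C_1$ hard tasks.

A task is *done* when its end lies in $R_i(X)$. Once all earlier tasks are done, the start of the next task lies in $R_i(X)$, because the gaps consist of edges of $X_0-F_i$. The last task ends at $y_i$. All tasks lie in the union of the original paths. So the next tasks of any set of demands form a routing.

Divide the coming rounds into $C_1$ phases. In each of the first $\mu^3$ rounds of a phase, every demand whose next task is borrowed attempts that task. After these rounds, every unfinished demand has a hard task next. These hard tasks are attempted together, using the induction hypothesis. We give up on a demand as soon as one of its attempts fails. All other demands finish within the $C_1$ phases.

This schedule belongs only to the analysis. Each attempted routing is fixed before the random choices used for it are made.

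*Borrowed tasks.* By (P2), each $F_j$ meets the interiors of at most $k\mu$ pieces of sampled paths.

Suppose $i$ attempts a borrowed task ending at the hub $y$. Then $y$ is interior to some $P_j$ with $j\in S$, and some hub $y'$ is interior to both $P_j$ and $P_i$. Given $y$, there are at most $\mu$ choices of $j$, then at most $\mu$ choices of $y'$, and then at most $L$ choices of $i$. Also $\mu^2L\le\mu^3/\rho\le\mu^3u(y)$.

So Corollary 10 applies with $\kappa=\mu^3=O(M^6)$. The total expected loss over these $C_1\mu^3$ rounds is $O(M^{18}\eta Q\log\nu)=o(Q)$.

*Hard tasks.* By (P3), the hard tasks of one phase have at most $M^{d-1}Q$ conflicts. At most $aM^2u(y)$ last pieces end at a vertex $y$. Other pieces end only at hubs, and at most $L\le\lceil8/\gamma\rceil M^2u(y)$ of them end at a hub $y$.

Apply the induction hypothesis with parameters $d-1$, $\ a+\lceil8/\gamma\rceil$ and $\gamma/(4C_1)$. This takes $O(M^6)$ rounds per phase. Its total expected loss over all phases is at most $\gamma Q/4$.

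Altogether we use $O(M^6)$ rounds, and the expected loss is at most $3\gamma Q/4+o(Q)$. ∎

**Corollary 12.** Let $0<\theta<1$. At cost $\tilde O(\nu^{6\varepsilon}/\theta)\,\tau(1+N/Q)$ we can ensure the following. For each fixed $I$ as in Theorem 3, at most $\theta Q$ of its demands are unserved, except with arbitrarily small inverse-polynomial probability.

*Proof.* Run Theorem 3, and discard the output if it costs more than four times the bound on its expected cost. By Markov's inequality, with probability at least $1/2$ the output is kept and leaves at most $Q/2$ demands of $I$ unserved. Take the union of $O(\log\nu)$ independent runs.

Repeat with $Q/2,Q/4,\dots$ in place of $Q$, applying the guarantee each time to the unserved part of $I$. Stop when the parameter is at most $\theta Q$ or less than 1. ∎

**Proof of Theorem 1(b).** Try every budget as $\tau$, and return the cheapest feasible result. One budget lies in $[\mathrm{OPT},2\,\mathrm{OPT}]$. For that budget, apply Corollary 12 to the unserved demands with $Q=N$ and $\theta=1/2$, and repeat $O(\log\nu)$ times. The total cost is $\tilde O(\nu^{6\varepsilon})\,\mathrm{OPT}$. Since $\nu=n^{O(k)}$, rescaling $\varepsilon$ completes the proof. ∎

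## 8. Arbitrary pairs

The *density* of an edge set is its cost divided by the number of remaining demands it serves. The next lemma is a fault-tolerant version of the junction-tree subroutine of [CEGS]. Its proof uses the round-or-cut method.

**Lemma 13.** Suppose we are given a vertex $r$, a number $\tau$ and an integer $Q\ge1$. Suppose some edge set of cost at most $\tau$ serves a set $I$ of $Q$ demands by paths through $r$. Then, with high probability, we can find in polynomial time an edge set of density $\tilde O(\nu^{6\varepsilon})\,\tau/Q$.

*Proof.* Discard the demands whose failure set contains $r$, and let $N$ be the number left. Split each $(s,t,F)$ into two halves, $(s,r,F)$ and $(r,t,F)$. The second halves form a single-source instance in $G$. The first halves form one in the reverse of $G$. Serving both halves serves the demand.

Let $H_N=\sum_{j\le N}1/j$ and $\theta=1/(16H_N)$. Run the ellipsoid method over $z\in[0,1]^N$ with the constraint $\sum_iz_i\ge Q/2$. Given a point that satisfies these constraints, proceed as follows.

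Sort the coordinates in decreasing order. Some $j$ satisfies $jz_{(j)}\ge Q/(2H_N)=8\theta Q$. Let $J$ consist of the first $j$ demands, so that $|J|\ge8\theta Q$. Apply Corollary 12 with parameters $\tau,Q,\theta$ to the first halves of $J$, and separately to the second halves.

* Suppose each call leaves at most $|J|/3$ halves unserved. Then the union of the two outputs serves at least $|J|/3$ demands. It costs $\tilde O(\nu^{6\varepsilon})\tau(1+|J|/Q)=\tilde O(\nu^{6\varepsilon})\tau|J|/Q$. Return it.
* Otherwise one call leaves a set $U\subseteq J$ unserved with $|U|>|J|/3$. Then $z(U)>2\theta Q$. Return the violated constraint $z(U)\le2\theta Q$ to the ellipsoid method.

Apply the guarantee of Corollary 12 to $I\cap J$. With high probability, all the polynomially many sets $U$ generated satisfy $|I\cap U|\le\theta Q$. In that event every constraint holds at all points of $[0,1]^N$ within $\ell_\infty$-distance $\theta/N$ of the indicator vector of $I$. These points have volume $(\theta/N)^N$. So the first case must occur within polynomially many iterations. ∎

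**Proof of Theorem 1(a).** We follow the thick/thin scheme of [FKN, BBMRY], using Fact A and Lemma 13 to handle failures. Here $n$ counts the vertices of the original graph. As before, assume $\mathrm{OPT}\le\tau\le2\,\mathrm{OPT}$.

Let $G_0$ consist of the edges of cost at most $\tau/n^{2/3}$. For a demand $i=(s,t,F)$, let $V(i)$ be the set of vertices on $s$–$t$ walks in $G_0-F$. Call $i$ *thick* if $|V(i)|\ge n^{2/3}$.

Sample $O(n^{1/3}\log n)$ vertices. With high probability the sample meets $V(i)$ for every thick $i$. For each sampled vertex, buy the subgraphs of Fact A rooted at it, both in $G_0$ and in the reverse of $G_0$. This serves all thick demands. The cost is
$$O(n^{1/3}\log n)\cdot2gn\cdot\tau/n^{2/3}=O(n^{2/3}\log n)\,\tau .$$

Now suppose $N$ demands remain, none of them thick. We show how to find an edge set of density $\tilde O(\nu^{6\varepsilon}n^{2/3})\,\tau/N$. Fix a path for each remaining demand in an optimal solution.

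*Case 1: at least $N/2$ of these paths use an edge outside $G_0$.* The optimal solution has at most $n^{2/3}$ such edges. So some vertex lies on at least $Q=\lceil N/(2n^{2/3})\rceil$ of the paths. Apply Lemma 13 with every vertex as $r$.

*Case 2: at least $N/2$ of these paths lie in $G_0$.* Solve an LP for capacities $x$ on $G_0$ and values $z_i\in[0,1]$. Require that $c(x)\le\tau$, that $\sum_iz_i\ge N/2$, and that $x$ supports an $s$–$t$ flow of value $z_i$ in $G_0-F$ for each demand $i=(s,t,F)$. This LP is feasible, and at least $N/3$ demands have $z_i\ge1/4$.

Keep each edge independently with probability $\min\{1,8n^{2/3}x_e\}$. Consider a demand with $z_i\ge1/4$. The graph $G_0[V(i)]-F$ has at most $2^{n^{2/3}}$ cuts separating $s$ from $t$, and each has capacity at least $1/4$. Each such cut is missed with probability at most $e^{-2n^{2/3}}$.

So with high probability all these demands are served. The expected cost is at most $8n^{2/3}\tau$. The best of $O(\log n)$ repetitions has density $O(n^{2/3})\,\tau/N$ with high probability.

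Run both procedures, buy the output of least density, remove the served demands, and repeat. The usual harmonic-sum bound gives total cost $\tilde O(\nu^{6\varepsilon}n^{2/3})\,\tau$. Since $\nu=n^{O(k)}$, rescaling $\varepsilon$ proves the theorem. ∎
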